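\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}

\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Log-Brunn-Minkowski with a remainder]{A remainder term in the local logarithmic Brunn-Minkowski inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

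\begin{abstract}
We strengthen the local logarithmic Brunn-Minkowski inequality, for arbitrary convex bodies, by a remainder term that is governed by the distance of the reference body to the direct sums. As consequences, we find all equality cases of the local inequality and prove quadratic stability estimates for the logarithmic Brunn-Minkowski and Minkowski inequalities. The main tool is a quantitative splitting theorem for moment maps.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}

Let $\mathcal{K}^n$ be the set of convex bodies in $\R^n$ with nonempty interior, and let $\mathcal{K}^n_s$ consist of those with $K=-K$. We write $h_K$ for the support function, $S_K$ for the surface area measure, and $\V$ for mixed volume; see \cite{Sch14}. The Wulff shape of a positive continuous function $h$ on $S^{n-1}$ is
$$
 [h]:=\{x\in\R^n:\langle x,u\rangle\le h(u)\text{ for all }u\in S^{n-1}\},
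$$
and we put $K^{1-t}L^t:=[h_K^{1-t}h_L^t]$. B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ12} conjectured that for $K,L\in\mathcal{K}_s^n$, the Brunn-Minkowski inequality can be sharpened to
\begin{equation}
\label{eq:logbm}
 \Vol(K^{1-t}L^t)\ge\Vol(K)^{1-t}\,\Vol(L)^t,\qquad 0\le t\le1.
\end{equation}
Taken over all symmetric bodies, this statement has two equivalent infinitesimal forms \cite{BLYZ12,KM22,CHLL20,Put21}. The first is the logarithmic Minkowski inequality
\begin{equation}
\label{eq:logmink}
 \int\log\frac{h_L}{h_K}\,d\bar V_K\ge\frac1n\log\frac{\Vol(L)}{\Vol(K)},
 \qquad\text{where}\quad d\bar V_K:=\frac{h_K\,dS_K}{n\Vol(K)}
\end{equation}
is the cone volume probability measure. The second is the \emph{local logarithmic Brunn-Minkowski inequality} $\Delta(K,L)\ge0$, where
$$
 \Delta(K,L):=\frac{\V(L,K,\ldots,K)^2}{\Vol(K)}
 -\frac{n-1}{n}\,\V(L,L,K,\ldots,K)
 -\frac1{n^2}\int\frac{h_L^2}{h_K}\,dS_K.
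$$

\subsection{}

Van Handel \cite{vH} proved that $\Delta(K,L)\ge0$ when $K$ is a zonoid and $L$ is symmetric, and determined the equality cases in that setting. Later work treated bodies of revolution \cite{Iff} and unconditional bodies \cite{HI}. Wang \cite{Wang} showed that the local inequality, if true in general, has only trivial equality cases for smooth $K$.

In September 2026, a preprint of OpenAI \cite{OAI} proved \eqref{eq:logbm} for all symmetric bodies, and with it the local inequality. Liu, Sun and Xiong \cite{LSX} then extended \eqref{eq:logbm} and \eqref{eq:logmink} to \emph{centered} bodies, that is, bodies with centroid at the origin. They also showed that equality holds in these two inequalities precisely for direct sums with dilated summands.

These results do not say how much is gained when $K$ is not a direct sum. To our knowledge, stability estimates for \eqref{eq:logbm} have been confined to special classes, most notably the bodies with $n$ independent reflection symmetries treated by B\"or\"oczky and De \cite{BD}. Nor does the classification in \cite{LSX} decide when $\Delta(K,L)=0$, since a strictly concave function may have vanishing second derivative at a point. The local inequality in fact has more extremals than the global one: if $K$ is a cube in $\R^3$ and $L$ is obtained from it by slightly truncating the vertices, then $\Delta(K,L)=0$ while \eqref{eq:logmink} is strict. We address both questions here.

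\subsection{}

We say that $K=D_1+\cdots+D_m$ is a \emph{direct sum} if the $D_i$ are compact convex sets whose dimensions are positive and add up to $n$. The body $K$ is \emph{reducible} if it has such a representation with $m\ge2$. The affine invariant
$$
 \sigma(K):=\inf\bigg\{\frac{\Vol(K\triangle D)}{\Vol(K)}:D\in\mathcal{K}^n\text{ reducible}\bigg\}\in[0,1]
$$
vanishes only for reducible $K$ (Lemma \ref{lem:closed}). In dimension one we set $\sigma(K):=1$. For a lower-dimensional set, $\sigma$ is computed in its affine hull.

Instead of symmetry, we only need the following normalization.

\begin{defn*}
A pair $K,L\in\mathcal{K}^n$ is \emph{balanced} if the centroid of $K+tL$ is $o(t)$ as $t\downarrow0$.
\end{defn*}

In a balanced pair, $K$ is centered. Every pair of symmetric bodies is balanced. An arbitrary pair becomes balanced after suitable translations of $K$ and $L$, because the centroid of $K+tL$ is a rational function of $t$ \cite[\S5.4]{Sch14}.

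Write $\Var_K$ for the variance with respect to $\bar V_K$. In the following statements, $n\ge2$ and $c_n>0$ depends only on $n$.

\begin{thm}
\label{thm:main}
Every balanced pair $K,L\in\mathcal{K}^n$, and in particular every pair $K,L\in\mathcal{K}^n_s$, satisfies
$$
 \Delta(K,L)\ge c_n\,\sigma(K)^5\,\Vol(K)\,\Var_K\bigg(\frac{h_L}{h_K}\bigg).
$$
\end{thm}

The next theorem removes the zonoid assumption from the description of the extremals in \cite{vH}. Recall that $u\in S^{n-1}$ is a \emph{$1$-extreme normal} of $K$ unless it is a sum of three linearly independent normal vectors at one boundary point of $K$.

\begin{thm}
\label{thm:equality}
A balanced pair $K,L\in\mathcal{K}^n$ satisfies $\Delta(K,L)=0$ if and only if
\begin{enumerate}[1.]
\item $K=D_1+\cdots+D_m$ is a direct sum of $m\ge1$ centered sets; and
\item for some $a_1,\ldots,a_m>0$, the support functions of $L$ and $a_1D_1+\cdots+a_mD_m$ agree at every $1$-extreme normal of $K$.
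\end{enumerate}
\end{thm}

For symmetric bodies, the remainder term can be integrated. We measure how far $K$ and $L$ are from being dilates by
$$
 \alpha(K,L):=\Vol\big(\Vol(K)^{-1/n}K\,\triangle\,\Vol(L)^{-1/n}L\big).
$$

\begin{cor}
\label{cor:main}
Let $K,L\in\mathcal{K}_s^n$ and $t\in[0,1]$. Then
\begin{equation}
\label{eq:stabbm}
 \log\frac{\Vol(K^{1-t}L^t)}{\Vol(K)^{1-t}\,\Vol(L)^t}\ge c_n\,t(1-t)\,\sigma(K)^7\,\alpha(K,L)^2.
\end{equation}
Moreover, if $K=D_1+\cdots+D_m$ is written as a direct sum of irreducible symmetric sets, then
\begin{equation}
\label{eq:stabmink}
 \int\log\frac{h_L}{h_K}\,d\bar V_K-\frac1n\log\frac{\Vol(L)}{\Vol(K)}
 \ge c_n\min_i\sigma(D_i)^7\inf_{a_i>0}\alpha\Big(\sum_i a_iD_i,L\Big)^2.
\end{equation}
\end{cor}

We add three comments on these statements.
\begin{enumerate}[$\bullet$]
\item In the language of Kolesnikov and Milman \cite{KM22}, Theorem \ref{thm:main} says that every $K\in\mathcal{K}_s^n$ satisfies the local $L^p$-Brunn-Minkowski inequality with $p=-nc_n\sigma(K)^5$. By Theorem \ref{thm:equality}, reducible bodies satisfy it for no $p<0$. Thus the exponent $p=0$ can be improved exactly when $K$ is irreducible.
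\item For every symmetric $K$, the coefficient in \eqref{eq:stabmink} is positive, so the deficit controls the squared distance of $L$ to the set of extremals. The exponent $2$ cannot be lowered in either inequality, as a ball and a nearby ellipsoid show.
\item The powers of $\sigma$ do not depend on the dimension. We do not claim that they are optimal, and we have not tracked $c_n$.
\end{enumerate}

\subsection{}

The proof starts from the method of \cite{OAI}. One approximates the uniform measure on $K$ by a smooth log-concave measure and computes in the coordinates given by its moment map. The second variation then becomes a sum of squares, one of which is the squared derivative of a matrix field $B$. From \cite{LSX} we take two further ideas: an exponential tilt can replace symmetry, and a constant field $B$ splits the moment potential. The latter is used there in a limiting argument along a segment on which equality holds. We include proofs of the facts we need from these two preprints.

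Our contribution is a quantitative form of the splitting, Proposition \ref{prop:split}. It is a Poincar\'e inequality that bounds the distance of $B$ to the \emph{scalar} matrices by the derivative of $B$, with a constant of order $\sigma(K)^{-5}$. No regularity of $K$ enters this constant. We then show that the same distance controls the variance of the perturbation on the boundary of $K$. Both bounds survive the passage to nonsmooth bodies.

\subsection{}

Section \ref{sec:prelim} collects the background on Wulff shapes and moment maps. Theorems \ref{thm:main} and \ref{thm:equality} are the subject of sections \ref{sec:main} and \ref{sec:eq}, and Corollary \ref{cor:main} is derived in section \ref{sec:impl}.

\section{Preliminaries}
\label{sec:prelim}

The letters $c,C$ denote positive constants that depend only on $n$. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. The Euclidean norm of a vector, matrix or tensor is $\|\cdot\|$. Dimension $n=1$ is allowed in all statements that do not involve $\Delta$.

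\subsection{Wulff shapes and direct sums}

The body $[h]$ depends continuously on $h$, and $h_{[h]}=h$ on $\supp S_{[h]}$. For $f\in C(S^{n-1})$, Alexandrov's variational lemma \cite[\S7.5]{Sch14} gives
\begin{equation}
\label{eq:alex}
 \frac{d}{dt}\Vol([h+tf])\Big|_{t=0}=\int f\,dS_{[h]},\qquad
 \frac{d}{dt}\log\Vol([he^{tf}])\Big|_{t=0}=n\int f\,d\bar V_{[h]}.
\end{equation}
Following \cite{LSX}, for a body $K$ with the origin in its interior we define
$$
 \G(K):=\min_{y\in\R^n}\log\int_Ke^{\langle y,x\rangle}dx.
$$
This functional is monotone under inclusion and additive over Cartesian products. The function being minimized is strictly convex and coercive, and its gradient at $y=0$ is the centroid $b(K)$. In particular, $\G(K)=\log\Vol(K)$ for centered $K$. Its Hessian is a covariance matrix, which is bounded below uniformly for $\|y\|\le1$ and for bodies near a given one. Hence
\begin{equation}
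\label{eq:tilt}
 \G(K')=\log\Vol(K')+O(\|b(K')\|^2)\quad\text{as $K'$ tends to a centered body.}
\end{equation}

\begin{lem}
\label{lem:closed}
If $\sigma(K)=0$, then $K$ is reducible.
\end{lem}

\begin{proof}
There are reducible bodies $K_j$ that converge to $K$ in measure, and therefore in the Hausdorff metric. Write $K_j=\Pi_jK_j+(\Id-\Pi_j)K_j$ with linear projections $\Pi_j\ne0,\Id$. As $\Pi_j$ maps $K_j-K_j$ into itself, these projections are bounded. Any limit point is a projection $\Pi\neq0,\Id$ with $K=\Pi K+(\Id-\Pi)K$.
\end{proof}

Every centered body is a direct sum of irreducible centered sets $D_i$, say of dimensions $n_i$. After a linear transformation their spans $E_i$ are orthogonal, and then
\begin{equation}
\label{eq:product}
 K=D_1\times\cdots\times D_m,\qquad \bar V_K=\sum_i\frac{n_i}{n}\,\bar V_{D_i},
\end{equation}
where $\bar V_{D_i}$ is computed in $E_i$ and lives on $S^{n-1}\cap E_i$.

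\subsection{Moment maps}

We call a centered log-concave probability measure \emph{round} if its covariance lies between $\frac12\Id$ and $2\,\Id$. Its density $\rho$ then obeys the standard bounds (see, e.g., \cite[\S5]{LV07})
\begin{equation}
\label{eq:density}
 c\,1_{\|x\|\le c}\le\rho(x)\le Ce^{-c\|x\|}.
\end{equation}
Every log-concave probability measure $\pi$ satisfies the Poincar\'e inequalities
\begin{equation}
\label{eq:poincare}
 \Big\|F-\int F\,d\pi\Big\|_{L^r(\pi)}\lesssim
 \Big(\int\|x\|^2d\pi\Big)^{1/2}\|\nabla F\|_{L^r(\pi)},\qquad1\le r\le2.
\end{equation}
The case $r=1$ is proved in \cite{KLS95,Bob99}, and the others follow by Cheeger's argument.

A \emph{moment potential} of $\mu$ is a smooth convex function $\varphi:\R^n\to\R$ such that $d\nu=e^{-\varphi(z)}dz$ is a centered probability measure whose image under $\nabla\varphi$ is $\mu$; see \cite{CEK15} for the general theory.

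\begin{lem}
\label{lem:growth}
A moment potential of a round measure satisfies $\varphi(z)\ge c\|z\|-C$ for all $z$, and $\varphi(z)\le C$ for $\|z\|\le c$.
\end{lem}

\begin{proof}
Let $Q=\Cov(\nu)^{1/2}$, and let $\rho$ be the density of the image of $\nu$ under $Q^{-1}$. For a unit vector $u$, we apply \eqref{eq:density} to $\mu$ and to $\rho$ to get
$$
 \|Qu\|\asymp\int|\langle x,Qu\rangle|\,d\mu=\int|\partial_u\rho|
 =2\int_{u^\perp}\max_{s}\rho(\zeta+su)\,d\zeta\asymp1.
$$
Thus $\|Q\|,\|Q^{-1}\|\lesssim1$, and the claim follows from \eqref{eq:density} for $\rho$.
\end{proof}

We call $d\mu=e^{-U}dx$ \emph{regular} if it is a centered probability measure with $U\in C^\infty(\R^n)$ and $\nabla^2U\ge a\,\Id$ for some $a>0$. The following is \cite[Lemma 3.1]{LSX}.

\begin{lem}
\label{lem:moment}
A regular measure has a moment potential $\varphi$ such that $\nabla\varphi$ is a diffeomorphism of $\R^n$, the Hessian $\nabla^2\varphi$ is bounded, and
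\begin{equation}
\label{eq:ma}
 \log\det\nabla^2\varphi=U(\nabla\varphi)-\varphi.
\end{equation}
\end{lem}

\begin{proof}
We may assume $\Cov(\mu)=\Id$. Condition $\mu$ on a ball of large radius $R$ and recenter it. The resulting round measure has a moment potential $\varphi_R$ by \cite[Theorem 1.1]{BB13}, and $\nabla^2\varphi_R\le\frac4a\Id$ by \cite[Proposition 3.1 and Remark 3.5]{Kla14}. By Lemma \ref{lem:growth}, the $\varphi_R$ are bounded in $C^2$ on compact sets, and their Monge-Amp\`ere equations then bound $\nabla^2\varphi_R$ from below there. The Evans-Krylov and Schauder estimates give a subsequence that converges smoothly on compact sets. Its limit $\varphi$ solves \eqref{eq:ma}, and is a moment potential of $\mu$ by dominated convergence. The image of $\nabla\varphi$ is dense, so the Legendre transform of $\varphi$ is finite everywhere and $\nabla\varphi$ is onto.
\end{proof}

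\subsection{The Bochner identity}
\label{sec:bochner}

Fix a regular measure $\mu$. We identify functions of $z$ with functions of $x=\nabla\varphi(z)$, and write $\E$ for the integral with respect to $\nu$ or $\mu$. Put
$$
 \partial_a=\frac{\partial}{\partial z^a},\qquad
 \partial^a=\frac{\partial}{\partial x_a},\qquad
 \tau_{ab}=\partial_a\partial_b\varphi,\qquad
 \Gamma_{abc}=\partial_a\tau_{bc},
$$
so that $\partial_a=\tau_{ab}\partial^b$; repeated indices are summed. Upper indices on a scalar function denote $x$-derivatives, as in $U^{ab}=\partial^a\partial^bU$. Indices are raised and lowered by the metric $\tau$, and $|\cdot|$ applied to a tensor is its norm in this metric. For example, $|dF|^2=\partial_aF\,\partial^aF$. The Brascamp-Lieb inequality \cite{BL76} for $\nu$ reads
\begin{equation}
\label{eq:bl}
 \Var(F)\le\E|dF|^2.
\end{equation}

The formal adjoint of $\partial_a$ is $\partial_a^*=x_a-\partial_a$, and that of $\partial^a$ is $U^a-\partial^a$. The operator with Dirichlet form $\E|dF|^2$ is therefore
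$$
 A=x_a\partial^a-\tau_{ab}\partial^a\partial^b=U^a\partial_a-\tau^{ab}\partial_a\partial_b.
$$
It satisfies $A1=0$ and $Ax_a=x_a$. Differentiating \eqref{eq:ma} twice yields
\begin{equation}
\label{eq:atau}
 A\tau_{cd}=\tau_{cd}-\Gamma_{abc}\Gamma^{ab}{}_d-U^{ab}\tau_{ac}\tau_{bd}.
\end{equation}
We will use cutoffs $\chi(x)=\chi_0(x/R)$, where $\chi_0\in C_c^\infty$ takes values in $[0,1]$ and equals $1$ near the origin. As $\tau$ is bounded, $\sup|d\chi|\to0$ and $A\chi$ stays uniformly bounded when $R\to\infty$.

To each $v\in C_c^\infty(\R^n)$ we associate the compactly supported fields
\begin{gather*}
 B^a_b=\partial_b\partial^av,\qquad M_{ab}=\tau_{ac}B^c_b,\qquad T^a_{bc}=\partial_cB^a_b,\\
 W_b=\partial_a^*B^a_b,\qquad H_{bc}=\partial_cW_b,\qquad g=A(A-1)v.
\end{gather*}
Note that $M=\tau B$ is symmetric, as $M^{ab}=v^{ab}$. Hence $|M-\beta\tau|^2=\tr(B-\beta\Id)^2$ for $\beta\in\R$. The relation $\partial_b\partial_a^*=\partial_a^*\partial_b+\tau_{ab}$ gives
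\begin{equation}
\label{eq:comm}
 W_b=\partial_b(A-1)v,\qquad H_{bc}=M_{bc}+\partial_a^*T^a_{bc}.
\end{equation}
Thus $H$ is symmetric and $g=(U^b-\partial^b)W_b$. Integrating by parts, we obtain
\begin{equation}
\label{eq:parts}
 \E[Fg]=\E[W_b\partial^bF],\qquad
 \E[vg]=\E|M|^2,\qquad
 \E g^2=\E|H|^2+\E[U^{ab}W_aW_b]
\end{equation}
for smooth $F$, as well as
\begin{equation}
\label{eq:trace}
 \E[U^{ab}M_{ab}]=\E[B^c_b\,\partial_cU^b]=\E[W_bU^b]=\E[\tau^{ab}H_{ab}].
\end{equation}

The next two lemmas are the ingredients we take from \cite{OAI}, in the nonsymmetric setting of \cite{LSX}.

\begin{lem}
\label{lem:dense}
The functions $g=A(A-1)v$ with $v\in C_c^\infty$ form a dense subspace of the orthogonal complement of the affine functions of $x$ in $L^2(\mu)$.
\end{lem}

\begin{proof}
Orthogonality is clear. Suppose $F\in L^2(\mu)$ is orthogonal to every $g$. Then $F$ is smooth by elliptic regularity, and $k:=(A-1)F$ satisfies $Ak=0$. Let $\theta=\sup|d\chi|$. Testing $Ak=0$ against $\chi^6k$, and $AF=F+k$ against $\chi^4k$ and $\chi^2F$, gives in turn
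\begin{gather*}
 \|\chi^3dk\|_{L^2}\le6\theta\|\chi^2k\|_{L^2},\qquad
 \|\chi^2k\|_{L^2}\le\|F\|_{L^2}+10\theta\|\chi\,dF\|_{L^2},\\
 \|\chi\,dF\|_{L^2}^2\le\|F\|_{L^2}\big(\|F\|_{L^2}+\|\chi^2k\|_{L^2}+2\theta\|\chi\,dF\|_{L^2}\big).
\end{gather*}
Let $R\to\infty$. The last two bounds show that $k,|dF|\in L^2$, and the first then shows that $k$ is constant. So $F_1=F+k$ satisfies $AF_1=F_1$. For $v=\chi F_1$, both $v$ and $Av$ converge to $F_1$ in $L^2$. By \eqref{eq:parts}, $\E|M|^2=\E[Av\,(Av-v)]\to0$. Thus $\partial^a\partial^bF_1=0$, and $F$ is affine.
\end{proof}

\begin{lem}[Bochner identity]
\label{lem:bochner}
Let $T^{\rm s}$ be the symmetrization of $T_{abc}$. Then
$$
 \E|H|^2-\E[U^{ab}\tau_{cd}B^c_aB^d_b]=\mathcal{R}:=
 \E\Big[|H-M|^2+\tfrac12|T|^2+\tfrac32|T^{\rm s}|^2\Big].
$$
\end{lem}

\begin{proof}
Inner products in this proof are taken in the metric $\tau$. Differentiating $B^a_b=v^{ad}\tau_{db}$ gives $T=S+P$, where $S^{abc}=v^{abc}$ is symmetric and $P^a_{bc}=v^{ad}\Gamma_{dbc}$. By \eqref{eq:comm}, we have $\E\langle H-M,M\rangle=\E\langle T,S\rangle$, so that
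\begin{equation}
\label{eq:b1}
 \E|H|^2=\E\big[|H-M|^2+|M|^2+2|S|^2+2\langle S,P\rangle\big].
\end{equation}
Next, multiply \eqref{eq:atau} by $N^{cd}=v^{ce}\tau_{ef}v^{fd}$ and integrate by parts:
$$
 \E[U^{ab}\tau_{cd}B^c_aB^d_b]=\E\big[|M|^2-|P|^2-\Gamma_{acd}\,\partial^aN^{cd}\big].
$$
At a given point, choose linear coordinates in which $\tau=\Id$ and $(v^{ab})$ is diagonal with entries $\lambda_a$. Then $P_{acd}=\lambda_a\Gamma_{acd}$ and $P^{\rm s}_{acd}=\frac13(\lambda_a+\lambda_c+\lambda_d)\Gamma_{acd}$, without summation. Hence
$$
 \Gamma_{acd}\,\partial^aN^{cd}=2\langle S,P\rangle+\sum_{a,c,d}\lambda_c\lambda_d\Gamma_{acd}^2
 =2\langle S,P\rangle+\tfrac32|P^{\rm s}|^2-\tfrac12|P|^2.
$$
Subtracting from \eqref{eq:b1}, we find that the left side of the claimed identity equals
$$
 \E\big[|H-M|^2+2|S|^2+4\langle S,P\rangle+\tfrac12|P|^2+\tfrac32|P^{\rm s}|^2\big].
$$
This is $\mathcal{R}$, because $T^{\rm s}=S+P^{\rm s}$ and $\langle S,P\rangle=\langle S,P^{\rm s}\rangle$.
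\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:main}

All our results will be deduced from the following statement about Wulff shapes. The concavity assertion is due to \cite{OAI,LSX}; the new part is the quadratic term.

\begin{thm}
\label{thm:wulff}
Let $h,f\in C(S^{n-1})$ with $h>0$, and suppose $K=[h]$ is centered. Then $G(t)=\G([he^{tf}])$ is concave, and as $t\to0$
$$
 G(t)\le\log\Vol(K)+nt\int f\,d\bar V_K-c\,\sigma(K)^5\Var_K(f)\,t^2+o(t^2).
$$
\end{thm}

We first explain why this suffices.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f=h_L/h_K$ and $K_t=[h_Ke^{tf}]$ for small $t>0$. Then $h_Ke^{tf}=h_{K+tL}+t^2r_t$, where $r_t\to h_L^2/(2h_K)$ uniformly. By \eqref{eq:alex} and the weak continuity of surface area measures,
$$
 \Vol(K_t)-\Vol(K+tL)=t^2\int_0^1\!\!\int r_t\,dS_{[h_{K+tL}+st^2r_t]}\,ds
 =\frac{t^2}{2}\int\frac{h_L^2}{h_K}\,dS_K+o(t^2).
$$
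Moreover, $K_t$ lies between two dilates of $K+tL$ by factors $1+O(t^2)$. As the pair is balanced, $b(K_t)=o(t)$, and \eqref{eq:tilt} gives $\G(K_t)=\log\Vol(K_t)+o(t^2)$. Expanding $\Vol(K+tL)$ in mixed volumes, we arrive at
\begin{equation}
\label{eq:expansion}
 \G(K_t)=\log\Vol(K)+nt\int f\,d\bar V_K-\frac{n^2\Delta(K,L)}{2\Vol(K)}\,t^2+o(t^2).
\end{equation}
Now compare with Theorem \ref{thm:wulff}.
\end{proof}

We turn to Theorem \ref{thm:wulff}. After some a priori bounds, we prove the splitting estimate for regular measures, insert it into the second variation, and finally let the measures converge to the uniform measure $\mu_K$ on $K$.

\subsection{A priori bounds}

The bound on $\tau$ in Lemma \ref{lem:moment} degenerates in the limit. We use moment bounds instead, of the kind proved by Klartag \cite{Kla14}.

\begin{lem}
\label{lem:apriori}
Let $\mu$ be regular and round. Then $\|\tau^{-1}\|\lesssim\|\tau\|^{n-1}e^\varphi$, and for all $k\ge0$ and $\lambda<1$
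$$
 \E\big[(1+\|z\|+\|\tau\|)^ke^{\lambda\varphi}\big]\le C(n,k,\lambda).
$$
\end{lem}

\begin{proof}
By \eqref{eq:ma} and \eqref{eq:density}, $\det\tau=e^{U-\varphi}\gtrsim e^{-\varphi}$. This proves the first claim. For the second, H\"older's inequality and Lemma \ref{lem:growth} reduce us to bounding $\E\rho^k$ for $\rho=\tau_{11}$ and $k\ge2$; the other diagonal entries are treated in the same way.

By Cauchy-Schwarz, $|d\rho|^2\le\rho\,\Gamma_{ab1}\Gamma^{ab}{}_1$. Hence \eqref{eq:atau} implies $A\log\rho\le1$. We test this against $\chi^2\rho^k$ and remove the cutoff, using that $\rho$ is bounded, to obtain
$$
 k\,\E[\rho^{k-2}|d\rho|^2]\le\E\rho^k.
$$
Let $Y=\E[x_1^2\rho^{k-1}]$. Since $\rho=\partial_1x_1$ and $|\partial_1\rho|\le\rho^{1/2}|d\rho|$, integration by parts gives
$$
 \E\rho^k=Y-(k-1)\,\E[x_1\rho^{k-2}\partial_1\rho]\le Y+(kY\,\E\rho^k)^{1/2}.
$$
Thus $\E\rho^k\le(k+2)Y$. By H\"older's inequality $\E\rho^k\le(k+2)^k\,\E|x_1|^{2k}$, and we conclude by \eqref{eq:density}.
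\end{proof}

\subsection{The splitting estimate}

Suppose for a moment that $B$ were constant. As $\tau B$ is symmetric, $\tau$ would be block diagonal with respect to the eigenspaces of $B$. So either $B$ is scalar, or $\varphi$ splits and $\mu$ is a product measure. The following proposition makes this alternative quantitative. We write $d_{\rm TV}(\mu,\mu')=\sup_E|\mu(E)-\mu'(E)|$.

\begin{prop}
\label{prop:split}
Let $K$ be centered with $\sigma:=\sigma(K)>0$. Let $\mu$ be a regular measure with $d_{\rm TV}(\mu,\mu_K)\le\sigma/24$ and $\frac12\Cov(\mu_K)\le\Cov(\mu)\le2\Cov(\mu_K)$. Then for every $v\in C_c^\infty(\R^n)$
$$
 \min_{\beta\in\R}\E|M-\beta\tau|^2\lesssim\sigma^{-5}\,\E|T|^2.
$$
\end{prop}

\begin{proof}
The statement is invariant under a linear change of $x$ together with the dual change of $z$. We may thus assume $\Cov(\mu_K)=\Id$, so that $\mu$ is round. Put
$$
 \varepsilon=(\E|T|^2)^{1/2},\qquad w=e^{-\varphi/5}.
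$$
The purpose of the weight $w$ is to compensate for the degeneracy of $\tau$ at infinity.

\smallskip
\emph{Step 1: $B$ is close to a constant matrix.} By the definition of $|T|$ and Lemma \ref{lem:apriori},
$$
 \|\nabla_zB\|\le\|\tau\|\,\|\tau^{-1}\|^{1/2}|T|\lesssim\|\tau\|^{(n+1)/2}e^{\varphi/2}|T|.
$$
H\"older's inequality and the same lemma give
$$
 \|w\nabla_zB\|_{L^{6/5}(\nu)}\lesssim\varepsilon\,\big(\E[\|\tau\|^{3(n+1)/2}e^{9\varphi/10}]\big)^{1/3}\lesssim\varepsilon.
$$
The probability measure proportional to $w^{6/5}d\nu$ is log-concave, and has second moment $\lesssim1$ by Lemma \ref{lem:growth}. By \eqref{eq:poincare}, there is a constant matrix $B_0$ with $\|w(B-B_0)\|_{L^{6/5}(\nu)}\lesssim\varepsilon$. Consequently $\E[w(1+\|\tau\|)\|B-B_0\|]\lesssim\varepsilon$.

Let $\Sigma=\E[w\tau]$, so that $\|\Sigma\|\lesssim1$. Integration by parts gives $\E\tau=\Cov(\mu)$. For a unit vector $u$ we therefore have
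$$
 \tfrac14\le(\E\,\tau(u,u))^2\le\Sigma(u,u)\,\E[w^{-1}\tau(u,u)]\lesssim\Sigma(u,u),
$$
so $\|\Sigma^{-1}\|\lesssim1$ as well. The matrix $\bar B=\Sigma^{-1}\E[w\tau B]$ thus satisfies $\|\bar B-B_0\|\lesssim\varepsilon$, whence
\begin{equation}
\label{eq:const}
 \E\big[w(1+\|\tau\|)\|B-\bar B\|\big]\lesssim\varepsilon.
\end{equation}
Since $\Sigma\bar B$ is symmetric, $\bar B$ is diagonalized by a linear map whose norm and inverse norm are $\lesssim1$. We make this change of variables. It affects \eqref{eq:density}, \eqref{eq:const}, and Lemmas \ref{lem:growth} and \ref{lem:apriori} only through their constants. From now on
$$
 \bar B=\mathrm{diag}(\beta_1,\ldots,\beta_n),\qquad\beta_1\le\cdots\le\beta_n,\qquad\ell:=\beta_n-\beta_1.
$$

\smallskip
\emph{Step 2: it suffices to bound $\ell$.} Let $\Theta=|M-\beta_1\tau|$. Differentiating $\Theta^2=\tr(B-\beta_1\Id)^2$ shows that $|d\Theta|\le|T|$ almost everywhere. So $\Var(\Theta)\le\varepsilon^2$ by \eqref{eq:bl}. On the other hand, $\Theta\le\|B-\beta_1\Id\|$, as $\tr X^2\le\|X\|^2$ for every matrix $X$. Hence $\E[w\Theta]\lesssim\varepsilon+\ell$ by \eqref{eq:const}. Now
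$$
 \E w\,\E\Theta\le\E[w\Theta]+\big(\E w^2\,\Var(\Theta)\big)^{1/2},
$$
and $\E w\asymp1$, $\E w^2\lesssim1$ by Lemma \ref{lem:growth}. We conclude that
\begin{equation}
\label{eq:scalar}
 \E|M-\beta_1\tau|^2=(\E\Theta)^2+\Var(\Theta)\lesssim\varepsilon^2+\ell^2.
\end{equation}
It remains to show that $\ell\lesssim\sigma^{-5/2}\varepsilon$. We may assume $\ell>0$, which forces $n\ge2$.

\smallskip
\emph{Step 3: $\mu$ is close to a product measure.} Choose $k$ with $\beta_{k+1}-\beta_k\ge\ell/n$, and split the coordinates into $I=\{1,\ldots,k\}$ and $J=\{k+1,\ldots,n\}$. As $\tau B$ is symmetric, for fixed $a,b$
$$
 (\beta_b-\beta_a)\tau_{ab}=(\tau(\bar B-B))_{ab}-(\tau(\bar B-B))_{ba}.
$$
By \eqref{eq:const}, the off-diagonal block of $\tau$ satisfies $\E[w\|\tau_{IJ}\|]\lesssim\varepsilon/\ell$.

Let $\nu_I,\nu_J$ be the marginals of $\nu$, with densities $e^{-\varphi_I},e^{-\varphi_J}$. Differentiating under the integral gives $\nabla\varphi_I(z_I)=\E[x_I\,|\,z_I]$. Given $z_I$, the law of $z_J$ is log-concave, and the derivative of $x_I$ in $z_J$ is $\tau_{IJ}$. Put $R_I=\E[\|z_J\|^2\,|\,z_I]^{1/2}$. Applying \eqref{eq:poincare} conditionally with $r=1$, and then H\"older's inequality, we obtain
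\begin{align*}
 \E\|x_I-\nabla\varphi_I\|&\lesssim\E[R_I\|\tau_{IJ}\|]\\
 &\le\big(\E[w\|\tau_{IJ}\|]\big)^{4/5}\big(\E[R_I^5\|\tau\|e^{4\varphi/5}]\big)^{1/5}
 \lesssim\gamma:=(\varepsilon/\ell)^{4/5}.
\end{align*}
The last step uses Lemma \ref{lem:apriori}, which by Jensen's inequality also bounds all moments of $R_I$. In the same way, $\E\|x_J-\nabla\varphi_J\|\lesssim\gamma$.

Next apply \eqref{eq:poincare}, with $r=1$, to the log-concave measure $\nu_I\otimes\nu_J$ and the relative density $e^{\varphi_I+\varphi_J-\varphi}$. This gives
\begin{equation}
\label{eq:tv}
 d_{\rm TV}(\nu,\nu_I\otimes\nu_J)\lesssim\E\|x-(\nabla\varphi_I,\nabla\varphi_J)\|\lesssim\gamma.
\end{equation}
Let $\pi$ be the product of the $I$- and $J$-marginals of $\mu$, and let $\Phi:\R^n\to[0,1]$ be $d^{-1}$-Lipschitz with $0<d\le1$. If $Z,Z'$ are independent with law $\nu$, then $\int\Phi\,d\mu$ and $\int\Phi\,d\pi$ are the means of $\Phi(x_I(Z),x_J(Z))$ and $\Phi(x_I(Z),x_J(Z'))$. Replacing $x_I,x_J$ by $\nabla\varphi_I,\nabla\varphi_J$ changes each mean by at most $C\gamma/d$. After the replacement, they are the integrals of one function with values in $[0,1]$ against $\nu$ and against $\nu_I\otimes\nu_J$. So \eqref{eq:tv} yields
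\begin{equation}
\label{eq:nearproduct}
 \Big|\int\Phi\,d\pi-\int\Phi\,d\mu\Big|\lesssim\frac{\gamma}{d}.
\end{equation}

\smallskip
\emph{Step 4: $K$ is close to a product.} Let $\pi_K$ be the product of the marginals of $\mu_K$, and let $\delta=\pi_K(\R^n\setminus K)$. We claim that $\sigma\le3\delta$. For $x$ in the interior of $K$, consider the reducible body
$$
 D_x=\{y_I:(y_I,x_J)\in K\}\times\{y_J:(x_I,y_J)\in K\}.
$$
The density of $\pi_K$ at $x$ is $\Vol(D_x)/\Vol(K)^2$. Also, if $x,y$ are independent with law $\mu_K$, then both $(y_I,x_J)$ and $(x_I,y_J)$ have law $\pi_K$. These two observations give
$$
 \int\frac{\Vol(D_x)}{\Vol(K)}\,\mu_K(dx)=1-\delta,\qquad
 \int\frac{\Vol(K\cap D_x)}{\Vol(K)}\,\mu_K(dx)\ge1-2\delta.
$$
So the mean of $\Vol(K\triangle D_x)/\Vol(K)$ is at most $3\delta$, proving the claim.

Now take $\Phi(x)=\min\{1,\mathrm{dist}(x,K)/d\}$, so that $\int\Phi\,d\mu_K=0$. By \eqref{eq:density}, the diameter of $K$ and the density of $\pi_K$ are $\lesssim1$. Hence $\int\Phi\,d\pi_K\ge\delta-Cd\ge\sigma/4$ if $d=c\sigma$ with $c$ small. As $d_{\rm TV}(\pi,\pi_K)\le2d_{\rm TV}(\mu,\mu_K)$, the hypothesis on $\mu$ gives
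$$
 \int\Phi\,d\pi-\int\Phi\,d\mu\ge\frac\sigma4-\frac{3\sigma}{24}=\frac\sigma8.
$$
By \eqref{eq:nearproduct}, $\sigma^2\lesssim(\varepsilon/\ell)^{4/5}$. Thus $\ell\lesssim\sigma^{-5/2}\varepsilon$, and \eqref{eq:scalar} finishes the proof.
\end{proof}

\subsection{The second variation}

Let $\omega$ be the uniform probability measure on $S^{n-1}$. For $q\ge1$ and a positive $h\in C(S^{n-1})$, set
$$
 \psi(s)=e^{q(s-1)},\qquad p(u)=\frac{u}{h(u)},\qquad
 \Psi_{q,h}(x)=\int\psi(\langle x,p\rangle)\,d\omega,
$$
and define
$$
 \G_q(h)=\min_{y\in\R^n}\log\int e^{\langle y,x\rangle-\Psi_{q,h}(x)}dx.
$$
Let $d\mu_{q,h}=e^{-U}dx$ be the probability measure proportional to the integrand at the minimizing $y$. It is centered. Abbreviating $s=\langle x,p\rangle$, we have
\begin{equation}
\label{eq:hess}
 U^{ab}=\int\psi''(s)\,p^ap^b\,d\omega.
\end{equation}
As $\psi''(s)\ge q^2e^{-q}$ on the hemisphere $s\ge0$, the measure $\mu_{q,h}$ is regular, and we use the notation of section \ref{sec:bochner} for it. Each derivative of $\psi$ is a multiple of $\psi$, and $\tau$ is bounded; this justifies the differentiations and integrations by parts below.

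The role of the cone volume measure is played by
\begin{equation}
\label{eq:m}
 dm_{q,h}:=\E[s\psi'(s)]\,d\omega=\E[\psi''(s)|p|^2]\,d\omega.
\end{equation}
Here $|p|^2=\tau(p,p)$, and the equality is integration by parts in $z$. This positive measure has total mass $\E[x_aU^a]=n$.

\begin{prop}
\label{prop:second}
For $f\in C(S^{n-1})$, the function $G_q(t)=\G_q(he^{tf})$ is smooth and concave, and $G_q'(0)=\int f\,dm_{q,h}$. If $\mu_{q,h}$ and $K$ satisfy the hypotheses of Proposition \ref{prop:split}, then
$$
 -G_q''(0)\gtrsim\sigma(K)^5\min_{\beta\in\R}\int(f-\beta)^2\,dm_{q,h}.
$$
\end{prop}

\begin{proof}
Let $F(x)=\int f\,s\psi'(s)\,d\omega$, and let $F^\perp$ be its component orthogonal to the affine functions. The minimizer $y$ depends smoothly on $t$ by the implicit function theorem. Differentiation and \eqref{eq:m} give $G_q'(0)=\E F$ and
$$
 G_q''(0)=\E(F^\perp)^2-\int f^2\,\E\big[\psi''(s)(|p|^2+s^2)\big]\,d\omega;
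$$
the minimization in $y$ accounts for the removal of the linear part of $F$.

Fix $v\in C_c^\infty$. As $W_b=\partial_a^*B^a_b$, we have $\E[\psi'(s)W_bp^b]=\E[\psi''(s)\tau(Bp,p)]$. By \eqref{eq:parts}, \eqref{eq:hess} and Lemma \ref{lem:bochner},
\begin{align*}
 \E[F^\perp g]=\E[Fg]&=\int f\,\E\big[\psi''(s)\big(\tau(Bp,p)+sW_bp^b\big)\big]\,d\omega,\\
 \E g^2&=\int\E\big[\psi''(s)\big(|Bp|^2+(W_bp^b)^2\big)\big]\,d\omega+\mathcal{R}.
\end{align*}
These formulas combine to
\begin{equation}
\label{eq:sos}
 -G_q''(0)+\E(F^\perp-g)^2=
 \int\E\big[\psi''(s)\big(|Bp-fp|^2+(W_bp^b-fs)^2\big)\big]\,d\omega+\mathcal{R}.
\end{equation}
By Lemma \ref{lem:dense}, we can make $\E(F^\perp-g)^2$ arbitrarily small. Thus $G_q''(0)\le0$, and concavity follows since $h$ was arbitrary.

For the last assertion, take the number $\beta$ that Proposition \ref{prop:split} provides for $v$. Expanding the square and using \eqref{eq:trace} and Lemma \ref{lem:bochner}, we find
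\begin{align*}
 \int\E\big[\psi''(s)|Bp-\beta p|^2\big]\,d\omega
 &=\E|H|^2-\mathcal{R}-2\beta\,\E[\tau^{ab}H_{ab}]+n\beta^2\\
 &\le\E|H-\beta\tau|^2\\
 &\le2\,\E|H-M|^2+2\,\E|M-\beta\tau|^2\lesssim\sigma(K)^{-5}\,\mathcal{R}.
\end{align*}
Write $(f-\beta)p=(Bp-\beta p)-(Bp-fp)$. By \eqref{eq:m} and \eqref{eq:sos},
$$
 \int(f-\beta)^2\,dm_{q,h}=\int\E\big[\psi''(s)|(f-\beta)p|^2\big]\,d\omega
 \lesssim\sigma(K)^{-5}\big(\E(F^\perp-g)^2-G_q''(0)\big).
$$
Another application of Lemma \ref{lem:dense} completes the proof.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm:wulff}]
Suppose that $q_j\to\infty$ and that $h_j\to h_\infty>0$ uniformly. Then $e^{-\Psi_{q_j,h_j}}\to1_{[h_\infty]}$ off the boundary of $[h_\infty]$. Since $\psi(s)\ge q(s-1)_+$, we also have $\Psi_{q_j,h_j}(x)\ge q_j(a\|x\|-1)_+$ for some $a>0$ independent of $j$. By dominated convergence,
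$$
 \int\big|e^{-\Psi_{q_j,h_j}}-1_{[h_\infty]}\big|\,e^{R\|x\|}dx\to0\quad\text{for every }R>0.
$$
So the convex functions of $y$ that define $\G_{q_j}(h_j)$ converge locally uniformly to the strictly convex coercive function that defines $\G([h_\infty])$. Their minima and minimizers converge too. Thus $\G_{q_j}(h_j)\to\G([h_\infty])$, and if $[h_\infty]$ is centered, then $\mu_{q_j,h_j}\to\mu_{[h_\infty]}$ in total variation and in covariance.

In particular, $G_q\to G$ pointwise, so $G$ is concave. Since $b([he^{tf}])=O(t)$, it follows from \eqref{eq:alex} and \eqref{eq:tilt} that $G$ is differentiable at $0$, with $G'(0)=n\int f\,d\bar V_K$.

Now take any sequences $q_j\to\infty$ and $t_j\to0$, and put $h_j=he^{t_jf}$. For $\tilde f\in C(S^{n-1})$, the concave functions $r\mapsto\G_{q_j}(h_je^{r\tilde f})$ converge pointwise to $\G([he^{r\tilde f}])$. The limit is differentiable at $r=0$, so the derivatives at $0$ converge. This says that $m_{q_j,h_j}\to n\bar V_K$ weakly. If $\sigma(K)>0$, then $\mu_{q_j,h_j}$ satisfies the hypotheses of Proposition \ref{prop:split} for large $j$, and Proposition \ref{prop:second} yields
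$$
 \limsup_{j\to\infty}G_{q_j}''(t_j)\le-2c\,\sigma(K)^5\Var_K(f).
$$
If $\sigma(K)=0$, this holds by concavity.

As the sequences were arbitrary, for each $\eta>0$ there are $q_0,t_0>0$ such that $G_q''(t)\le-2c\,\sigma(K)^5\Var_K(f)+2\eta$ for $q\ge q_0$ and $|t|\le t_0$. In this range
$$
 G_q(t)\le G_q(0)+tG_q'(0)-\big(c\,\sigma(K)^5\Var_K(f)-\eta\big)t^2,
$$
and it remains to let $q\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:equality}}
\label{sec:eq}

The remainder in Theorem \ref{thm:main} vanishes for reducible $K$. We first recover a nontrivial remainder by applying Theorem \ref{thm:wulff} to each summand. In the case of equality, this determines $h_L$ on $\supp S_K$. To reach the remaining $1$-extreme normals, we follow the last step of the argument in \cite[\S4]{vH}, which does not use the zonoid assumption. Theorem \ref{thm:equality} is invariant under invertible linear maps, so direct sums will be taken in the form \eqref{eq:product}.

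\subsection{The remainder for direct sums}

\begin{prop}
\label{prop:sum}
Let $K,L$ be balanced, and let $K=D_1\times\cdots\times D_m$. Then
$$
 \Delta(K,L)\gtrsim\Vol(K)\sum_i\sigma(D_i)^5\Var_{D_i}\bigg(\frac{h_L}{h_K}\bigg).
$$
\end{prop}

\begin{proof}
Let $f=h_L/h_K$. The $D_i$ are centered, and $h_K=h_{D_i}$ on $E_i$. Keeping only the constraints with normals in $\bigcup_iE_i$, we see that $[h_Ke^{tf}]\subseteq\prod_i[h_{D_i}e^{tf}]$, where the $i$th Wulff shape is formed in $E_i$. By Theorem \ref{thm:wulff} and \eqref{eq:product},
\begin{align*}
 \G([h_Ke^{tf}])&\le\sum_i\G([h_{D_i}e^{tf}])\\
 &\le\log\Vol(K)+nt\int f\,d\bar V_K-ct^2\sum_i\sigma(D_i)^5\Var_{D_i}(f)+o(t^2).
\end{align*}
The claim follows from \eqref{eq:expansion}.
\end{proof}

\begin{lem}
\label{lem:basic}
If $K=D_1\times\cdots\times D_m$ is centered and $L'=a_1D_1\times\cdots\times a_mD_m$ with $a_i>0$, then $\Delta(K,L')=0$.
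\end{lem}

\begin{proof}
We have $\Vol(K+tL')=\Vol(K)\prod_i(1+ta_i)^{n_i}$, and $h_{L'}=a_ih_K$ on $E_i$. Therefore
\begin{align*}
 -\frac{n^2\Delta(K,L')}{\Vol(K)}
 &=\frac{d^2}{dt^2}\log\Vol(K+tL')\Big|_{t=0}+n\int\frac{h_{L'}^2}{h_K^2}\,d\bar V_K\\
 &=-\sum_in_ia_i^2+\sum_in_ia_i^2=0.\qedhere
\end{align*}
\end{proof}

\subsection{The extremals}

Let $\Omega_K$ be the closure of the set of $1$-extreme normals of $K$. We need two known facts about bodies $K,L,L'\in\mathcal{K}^n$. First, the mixed area measure $S_{L,K,\ldots,K}$ is supported in $\Omega_K$ \cite[Theorem 4.5.3 and Lemma 7.6.15]{Sch14}. Second, by the theorem of Shenfeld and van Handel \cite{SvH22} (which is classical for $n=2$), the equality
\begin{equation}
\label{eq:quadratic}
 \V(L,L',K,\ldots,K)^2=\V(L,L,K,\ldots,K)\,\V(L',L',K,\ldots,K)
\end{equation}
implies that $h_L=ah_{L'}+\langle b,\cdot\rangle$ on $\Omega_K$ for some $a\ge0$ and $b\in\R^n$.

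\begin{proof}[Proof of Theorem \ref{thm:equality}]
Assume conditions 1 and 2, and let $L'=\sum_ia_iD_i$. Then $h_L-h_{L'}$ vanishes on the supports of $S_K$, $S_{L,K,\ldots,K}$ and $S_{L',K,\ldots,K}$. Hence $\Delta(K,L)$ and $\Delta(K,L')$ agree term by term, and Lemma \ref{lem:basic} gives $\Delta(K,L)=0$.

Conversely, assume $\Delta(K,L)=0$, and write $K=D_1\times\cdots\times D_m$ with irreducible factors. By Proposition \ref{prop:sum} and Lemma \ref{lem:closed}, the ratio $h_L/h_K$ equals a constant $a_i$ on $\supp S_{D_i}$. This constant is positive, since $\int h_L\,dS_{D_i}$ is a multiple of a mixed volume of full-dimensional bodies in $E_i$. Thus $L'=\sum_ia_iD_i$ satisfies $h_L=h_{L'}$ on $\supp S_K$.

The first and third terms of $\Delta(K,L)$ therefore equal those of $\Delta(K,L')$. As both deficits vanish, $\V(L,L,K,\ldots,K)=\V(L',L',K,\ldots,K)$. Furthermore, $L'$ is a Minkowski summand of $(\max_ia_i)K$, so $S_{L',K,\ldots,K}\le(\max_ia_i)S_K$. This gives $\V(L,L',K,\ldots,K)=\V(L',L',K,\ldots,K)$. Hence \eqref{eq:quadratic} holds, and $h_L=ah_{L'}+\langle b,\cdot\rangle$ on $\Omega_K$.

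On $\supp S_K$ we now have $(1-a)h_{L'}=\langle b,\cdot\rangle$. Integration against $S_K$ gives $a=1$, and then $b=0$ because $\supp S_K$ spans $\R^n$.
\end{proof}

\section{Implications}
\label{sec:impl}

To prove Corollary \ref{cor:main}, we use Theorem \ref{thm:wulff} to find an intermediate body $K^{1-s}L^s$ for which $\log(h_L/h_K)$ has small variance. For that body, near equality in the logarithmic inequality becomes near equality in Minkowski's first inequality. We can then apply the theorem of Figalli, Maggi and Pratelli \cite[Theorem 1.1]{FMP10}, which for $L,Q\in\mathcal{K}_s^n$ states that
\begin{equation}
\label{eq:fmp}
 \V(L,Q,\ldots,Q)\ge\Vol(L)^{1/n}\,\Vol(Q)^{1-1/n}\big(1+c\,\alpha(L,Q)^2\big).
\end{equation}
The asymmetry in \cite{FMP10} is minimized over translations. No translation is needed here, since by the Brunn-Minkowski inequality two symmetric convex bodies overlap most when their centers coincide.

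\begin{proof}[Proof of Corollary \ref{cor:main}]
We begin with \eqref{eq:stabbm}. Assume without loss of generality that $\Vol(K)=\Vol(L)=1$ and $\sigma:=\sigma(K)>0$. Put
$$
 f=\log\frac{h_L}{h_K},\qquad K_t=[h_Ke^{tf}],\qquad G(t)=\log\Vol(K_t),\qquad\varepsilon=G(\tfrac12).
$$
The bodies $K_t$ are symmetric, so $G(t)=\G(K_t)$ is concave, and it vanishes at $0$ and $1$. Hence $2t(1-t)\varepsilon\le G(t)\le2\varepsilon$ on $[0,1]$. It suffices to prove $\alpha(K,L)^2\lesssim\eta:=\varepsilon\sigma^{-7}$. Since $\alpha\le2$, we may suppose that $\eta$ is below a small constant depending on $n$.

\smallskip
\emph{Step 1: an intermediate body.} Let $\Lambda=\max\{1,\max|f|\}$ and $t_0=c\sigma/\Lambda$. We have $e^{-t\Lambda}K\subseteq K_t\subseteq e^{t\Lambda}K$. So if $c\le\frac14$ is small enough, then $\sigma(K_t)\ge\sigma/2$ for $t\in[t_0,2t_0]$. Applying Theorem \ref{thm:wulff} with $h=h_Ke^{tf}$, we get
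$$
 -G''(t)\gtrsim\sigma^5\Var_{K_t}(f)\quad\text{for almost every }t\in[t_0,2t_0].
$$
On the same interval, concavity gives $|G'|\le2\varepsilon/t_0$, so the integral of $-G''$ over it is at most $4\varepsilon/t_0$. Recall that $G'(t)=n\int f\,d\bar V_{K_t}$. It follows that for some $s\in[t_0,2t_0]$, the body $Q=K_s$ satisfies
\begin{equation}
\label{eq:good}
 \Big|\int f\,d\bar V_Q\Big|\lesssim\eta\Lambda,\qquad\int f^2\,d\bar V_Q\lesssim\eta\Lambda^2.
\end{equation}
On $\supp S_Q$ we have $h_K=e^{-sf}h_Q$ and $h_L=e^{(1-s)f}h_Q$.

\smallskip
\emph{Step 2: $\Lambda$ is bounded.} Let $r=\max f\ge0$, so that $L\subseteq e^rK$. For $u\in S^{n-1}$ and $\lambda>0$, the part of $K$ in the slab $|\langle x,u\rangle|\le\lambda h_K(u)$ has volume at most $2\lambda h_K(u)\Vol_{n-1}(K\cap u^\perp)\le n\lambda$. With $\lambda=e^{f(u)-r}$, this part contains $e^{-r}L$. Hence $f(u)\ge-(n-1)r-\log n$, and $\Lambda\lesssim1+r$.

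Let $\|\cdot\|_K$ be the norm with unit ball $K$, and choose $x\in L$ with $\|x\|_K=e^r$. Then $\|x\|_Q\ge e^{r-1}$. The function $|\langle x,u\rangle|/h_Q(u)$ is at most $\|x\|_Q$. By Cauchy's projection formula, its mean is
$$
 \int\frac{|\langle x,u\rangle|}{h_Q(u)}\,d\bar V_Q
 =\frac{2\|x\|\,\Vol_{n-1}(Q|x^\perp)}{n\Vol(Q)}\ge\frac{\|x\|_Q}{n},
$$
since chords of $Q$ parallel to $x$ have length at most $2\|x\|/\|x\|_Q$. So this function is at least $\|x\|_Q/(2n)$ on a set of $\bar V_Q$-measure at least $1/(2n)$. As $h_L\ge|\langle x,\cdot\rangle|$, we have $(1-s)f\ge r-1-\log(2n)$ almost everywhere on that set. Now \eqref{eq:good} gives $(r-C)_+^2\lesssim\eta(1+r)^2$. For small $\eta$ this forces $r\lesssim1$, and thus $\Lambda\lesssim1$.

\smallskip
\emph{Step 3: conclusion.} Since $|f|\lesssim1$, Taylor's formula and \eqref{eq:good} yield
$$
 \frac{\V(L,Q,\ldots,Q)}{\Vol(Q)}=\int e^{(1-s)f}\,d\bar V_Q\le1+C\eta.
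$$
As $\Vol(Q)\le e^{2\varepsilon}$, it follows from \eqref{eq:fmp} that $\alpha(L,Q)^2\lesssim\eta$. The same argument gives $\alpha(K,Q)^2\lesssim\eta$, and the triangle inequality proves \eqref{eq:stabbm}.

\smallskip
We finally deduce \eqref{eq:stabmink}. Denote its left side by $\mathcal{D}(K,L)$. Dividing \eqref{eq:stabbm} by $t$ and letting $t\downarrow0$ gives $\mathcal{D}(K,L)\gtrsim\sigma(K)^7\alpha(K,L)^2$. This also holds in dimension one, where both sides vanish. By linear invariance, we may assume \eqref{eq:product}. Let $L_i$ be the projection of $L$ onto $E_i$, and let $\hat L=L_1\times\cdots\times L_m\supseteq L$. Then
$$
 n\mathcal{D}(K,L)=\sum_in_i\mathcal{D}(D_i,L_i)+\log\frac{\Vol(\hat L)}{\Vol(L)}
 \gtrsim\sum_i\sigma(D_i)^7\alpha(D_i,L_i)^2+\alpha(\hat L,L)^2,
$$
where we used $\alpha(\hat L,L)\le2(1-\Vol(L)/\Vol(\hat L))$. Choose $a_i$ so that $a_iD_i$ and $L_i$ have the same volume in $E_i$. Then $\alpha(\sum_ia_iD_i,\hat L)\le\sum_i\alpha(D_i,L_i)$, and \eqref{eq:stabmink} follows from the triangle inequality.
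\end{proof}

\end{document}
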